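\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\m}{\mathsf m}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\Oi}{O_\infty}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ric}{Ric}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\allowdisplaybreaks[2]
\numberwithin{equation}{section}

\title[Rigidity and index of Hermitian instantons]{Sharp rigidity and the Morse index of Hermitian gravitational instantons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that on a Hermitian non-K\"ahler ALF instanton every infinitesimal Einstein deformation of sublinear growth is a rescaling, up to gauge. For the Kerr and Chen-Teo metrics, every deformation of subquadratic growth is tangent to the known family. Both rates are optimal.

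We also compute the Morse index of every Hermitian non-K\"ahler instanton. It is one for Kerr, Taub-bolt and Page, and two for Chen-Teo and Chen-LeBrun-Weber. The ALE case is settled by proving M.~Li's conjecture that Eguchi-Hanson is the only example.
\end{abstract}

\maketitle

\section{Introduction}

In this paper a gravitational instanton is an oriented Einstein 4-manifold $(M,g)$, $\Ric=\Lambda g$, which is either compact, or complete and Ricci-flat with an asymptotically locally Euclidean (ALE) or asymptotically locally flat (ALF) end. ALF is meant in the sense of \cite[Definition 1.1]{BG}, and an ALF end with cross-section $S^2\times S^1$ is called AF. We call the instanton Hermitian non-K\"ahler if $W^+\not\equiv0$ and $g$ is Hermitian, but not K\"ahler, for a complex structure $J$ inducing the orientation.

Such metrics are conformally K\"ahler \cite{Der,LeB97}, and they have largely been classified. The compact ones are the Page and Chen-LeBrun-Weber metrics, on $\mathbb{CP}^2$ blown up at one and two points \cite{LeB12}. By Biquard and Gauduchon \cite{BG} and Li \cite{Li2}, the ALF ones are Taub-NUT with reversed orientation, Taub-bolt, and the two AF families of Kerr and Chen-Teo. Li conjectured that Eguchi-Hanson with reversed orientation is the only ALE example, and proved this when the group at infinity lies in $SU(2)$ \cite{Li1}. Araneda and Lucietti proved it for toric metrics \cite{AL}.

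Biquard, Gauduchon and LeBrun established local rigidity in the ALF case \cite{BGL}. Andersson and Araneda \cite{AA} then proved infinitesimal rigidity and integrability: a solution of the linearized Einstein equation which is tangent to a curve of ALF metrics, with the corresponding fall-off of derivatives, is tangent to the moduli space up to gauge. Our first theorem replaces these hypotheses by a bound on growth alone. Here $r$ is comparable at infinity to the distance from a point.

\begin{thm}\label{thm:rigid}
Let $(M,g)$ be a Hermitian non-K\"ahler ALF instanton, and let $h$ be a smooth solution of the linearized Ricci-flat equation.
\begin{enumerate}
\item[(a)] If $|h|=o(r)$, then $h=cg+\cL_Xg$ for a constant $c$ and a vector field $X$.
\item[(b)] If $(M,g)$ is AF and $|h|=o(r^2)$, then, up to a Lie derivative of $g$, $h$ is tangent to the Kerr or Chen-Teo family.
\end{enumerate}
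Each statement becomes false if $o$ is replaced by $O$.
\end{thm}

Rigidity concerns the kernel of the Einstein operator $L=\frac12\nabla^*\nabla-\mathring R$. On transverse traceless (TT) tensors, $-L$ is the Hessian of the Einstein-Hilbert functional, and the number of negative eigenvalues of $L$ is the Morse index of the instanton. The negative mode of Schwarzschild goes back to \cite{GPY}. Biquard and Ozuch \cite{BO} constructed negative directions on Hermitian instantons from anti-self-dual harmonic forms, and Ozuch \cite{Oz} extended instability to non-Hermitian examples. These constructions bound the index from below. We obtain its exact value.

\begin{thm}\label{thm:index}
Let $(M,g)$ be a Hermitian non-K\"ahler instanton, and count eigenvalues with multiplicity.
\begin{enumerate}
\item[(a)] If $M$ is ALF, then $L$ has exactly $b_2(M)$ negative eigenvalues on $L^2$: none for Taub-NUT, one for Kerr and Taub-bolt, and two for Chen-Teo. The eigentensors are TT. The solutions of $Lh=0$ that tend to zero at infinity are the Hessians of the asymptotically linear harmonic functions.
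\item[(b)] If $M$ is compact, then on TT tensors $L$ has exactly $b_2^-(M)$ negative eigenvalues: one for Page and two for Chen-LeBrun-Weber. It has no eigenvalue in $[-\Lambda/3,0]$.
\end{enumerate}
\end{thm}

In particular the two compact metrics are infinitesimally rigid. (The compact case is mentioned in the abstract of \cite{AA}, while the theorem there is stated for ALF metrics.) The Hessian of $\int|W|^2$ on TT tensors is a positive multiple of $L(L+\Lambda/3)$ \cite{Kob}. So (b) also shows that their conformal classes are strictly stable critical points of the Weyl functional.

It remains to consider ALE instantons.

\begin{thm}\label{thm:ALE}
Every Hermitian non-K\"ahler ALE instanton is an Eguchi-Hanson space with reversed orientation.
\end{thm}

For Eguchi-Hanson it is known that $L\ge0$, and that the decaying kernel comes from scalings and rotations, see \cite{Biq}. Thus rigidity and the index are determined for all Hermitian non-K\"ahler instantons.

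Our method is to put a deformation in a gauge where it preserves the K\"ahler form. The second variation is then a square minus a term proportional to the frequency along the canonical Killing field, and a weighted Bochner identity controls this term with exactly the constant needed. Both identities are derived in section \ref{sec:id}. Theorems \ref{thm:index} and \ref{thm:rigid} are proved in section \ref{sec:rig}, and Theorem \ref{thm:ALE} in section \ref{sec:ALE}.

\section{Two integral identities}\label{sec:id}

\subsection{Preliminaries}
Write $(\cdot,\cdot)$ for the $L^2$ product of $g$, $\delta$ for minus the divergence, and $\Delta=dd^*+d^*d$. Let $\delta^*\xi=\frac12\cL_{\xi^\sharp}g$, with trace-free part $\delta_0^*\xi$, and let $\mathcal B=\delta+\frac12d\tr$. The linearization of $\Ric-\Lambda g$ is $L-\delta^*\mathcal B$. With $\Delta'=\frac12(\Delta-2\Lambda)$ one has the standard formulas \cite{Besse}
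\begin{equation}\label{std}
\begin{gathered}
L\delta_0^*=\delta_0^*\Delta',\qquad \delta L=\Delta'\delta,\qquad \tr L=\Delta'\tr,\\
\mathcal B\delta^*=\Delta',\qquad \delta\delta_0^*=\Delta'+\tfrac14dd^* .
\end{gathered}
\end{equation}
For trace-free $k$ put $Q(k)=(Lk,k)-(\delta k,\delta k)$. If $u=d^*\xi$, then \eqref{std} gives
\begin{equation}\label{dd}
(L-\delta_0^*\delta)\delta_0^*\xi=-\tfrac14\delta_0^*du,\qquad d^*\delta\delta_0^*\xi=(\tfrac34\Delta-\Lambda)u .
\end{equation}
So if $h$ is TT and there are no boundary terms,
\begin{equation}\label{gauge}
(Lh,h)=Q(h+\delta_0^*\xi)+\tfrac3{16}\big[(du,du)-\tfrac43\Lambda(u,u)\big].
\end{equation}

From now on $(M,g)$ is a Hermitian non-K\"ahler instanton. By \cite{Der,LeB97,BG,Li1} there is a function $x>0$ such that $\hat g=x^2g$ is K\"ahler, with form $\omega=\hat g(J\cdot,\cdot)$. The scalar curvature $s$ of $\hat g$ is a positive constant multiple of $x$. The field $K=J\hat\nabla x$ preserves $g$, $J$ and $x$. If $M$ is compact then $\Lambda>0$, and otherwise $x\to0$ at infinity.

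The flow of $K$ preserves the proper function $1/x$, so its closure in the isometry group is a compact torus. Put $\m=-i\cL_K$. A complex tensor has \emph{weight} $m\in\mathbb R$ if $\m U=mU$, and is \emph{invariant} if $m=0$. Averaging against characters of the torus decomposes tensors into weights. This preserves compact support and commutes with all operators below.

We use the following facts from \cite[\S1]{BO}, which build on work of Biquard-Rollin and Delay. Identify trace-free symmetric tensors with $\Lambda^2_-\otimes\Lambda^2_+$ by composition, and let $d_-^*$ be the covariant codifferential on the first factor. Then
\begin{equation}\label{P}
P:=L-\tfrac23\delta_0^*\delta+\tfrac\Lambda3=d_-d_-^*-\tfrac23\delta_0^*\delta-W^+ .
\end{equation}
If $\hat P$ denotes the right side formed with $\hat g$, then
\begin{equation}\label{conf}
Pk=x\hat P(xk),\qquad \delta k=x^4\hat\delta(x^{-2}k).
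\end{equation}

Indices refer to a $\hat g$-unitary frame $Z_1,Z_2$ of $T^{1,0}M$, and repeated indices are summed. The derivatives $\nabla_j,\nabla_{\bar j}$ and the curvature $R_{j\bar k}$ are those of $\hat g$. \emph{In an integral with no measure displayed, the measure and the norms are those of $\hat g$.} The space $L^2(x^n)$ has norm $\|U\|_n^2=\int x^n|U|^2$. We have $x_{jk}=0$. Put
\[
V=x_{\bar j}Z_j,\qquad p=x_jx_{\bar j},\qquad t=x_{j\bar j},
\]
so that $\hat\nabla x=V+\bar V$, $K=i(V-\bar V)$, and for any function $w(x)$
\begin{equation}\label{div}
\tfrac12\operatorname{div}_{\hat g}(w\hat\nabla x)=tw+pw'.
\end{equation}
By the conformal transformation law of the Ricci tensor, the Einstein equation reads
\begin{equation}\label{ein}
R_{j\bar k}+\frac2x\,x_{j\bar k}=\mu\delta_{jk},\qquad \mu=\frac s4+\frac tx,\qquad \frac{2p}{x^2}-\frac tx=\frac s{12}-\frac{\Lambda}{3x^2}.
\end{equation}

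For a $(1,0)$-form $U_j$ with values in a tensor bundle, define
\[
DU=\nabla_1U_2-\nabla_2U_1,\quad \sigma=\nabla_{\bar j}U_j,\quad \gamma=\partial x\wedge U=x_1U_2-x_2U_1,\quad \beta=x_{\bar j}U_j,
\]
and $H=x_{j\bar k}\la U_k,U_j\ra$. Here $DU$ and $\gamma$ are components of $(2,0)$-forms, and $|\beta|^2+|\gamma|^2=p|U|^2$. The formal adjoint of $D$ is $D^*\chi=(\nabla_{\bar2}\chi,-\nabla_{\bar1}\chi)$.

The letter $A$ will denote a section of $S^2\Lambda^{1,0}$, and $B$ a section of $\Lambda^{1,0}\otimes\Lambda^{2,0}$. The formal adjoint of $A\mapsto DA$ sends $B$ to $D_s^*B$, the symmetric part of $D^*B$. The real $J$-anti-invariant symmetric tensors are those of the form
\[
k_A=x^{-2}(A+\bar A).
\]
For a complex function $\varphi$ let $(S\varphi)_{jk}=\nabla_j\nabla_k\varphi$. Since $\hat g$ is K\"ahler, $DS=0$. If $\phi$ is real and $\xi_\phi$ is $g$-dual to the Hamiltonian field $J\hat\nabla\phi$, then
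\begin{equation}\label{ham}
\delta_0^*\xi_\phi=k_{-iS\phi}.
\end{equation}

\subsection{The main identities}

\begin{lemma}\label{lem:id}
For compactly supported $A$ and $B$,
\begin{align}
\tfrac12Q(k_A)={}&\int x^{-2}|DA|^2-\int x^{-3}\la\m A,A\ra,\label{id1}\\
\int x^3|D_s^*B|^2={}&\int x^3\Big(\Big|DB+\frac{2\gamma}x\Big|^2+\frac12\Big|\sigma+\frac{2\beta}x\Big|^2+\frac s4|B|^2\Big)+\int x^2\la\m B,B\ra .\label{id2}
\end{align}
\end{lemma}

\begin{remark}
For invariant $A$, \eqref{id1} is closely related to the moment map picture of Apostolov and Maschler \cite{AM}. The terms in $\m$ are what allow us to treat deformations without symmetry.
\end{remark}

\begin{proof}
For any $U$ we have $\la DU,\gamma\ra=\la\hat\nabla_VU,U\ra-x_{\bar k}\la\nabla_jU_k,U_j\ra$. Multiply by $x^n$ and integrate the last term by parts. In the first term write $2V=(V-\bar V)+\hat\nabla x$ and use \eqref{div}. This gives
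\begin{equation}\label{rel}
\begin{aligned}
&2\re\int x^n\big(\la DU,\gamma\ra-\la\beta,\sigma\ra\big)\\
&\qquad=\int x^n\Big(\la\hat\nabla_{V-\bar V}U,U\ra+2H-\Big(t+\frac{np}x\Big)|U|^2+\frac{2n}x|\beta|^2\Big).
\end{aligned}
\end{equation}
On $(1,0)$-forms, $(\m\theta)_j=\hat\nabla_{V-\bar V}\theta_j+x_{j\bar k}\theta_k$. Hence the first two terms on the right add up to $\la\m A,A\ra$ when $U=A$, and to $\la\m B,B\ra+H-t|B|^2$ when $U=B$.

To prove \eqref{id1}, let $k=A+\bar A$. Let $I$ be the local almost complex structure with $IZ_1=\bar Z_2$, $IZ_2=-\bar Z_1$, and split $k=k'+k''$ into parts invariant under $I$ and $JI$. Each part is an anti-self-dual form composed with one of two orthogonal self-dual forms. At a point where the frame is parallel we therefore have, for the metric $\hat g$,
\[
|d_-^*k|^2=2|\hat\delta k'|^2+2|\hat\delta k''|^2=|\hat\delta k|^2+|\hat\delta(k(I\cdot,I\cdot))|^2=2|\sigma|^2+2|DA|^2 .
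\]
Since $\hat W^+=-s/12$ on $\omega^\perp$, it follows that
\[
\tfrac12\int\la\hat Pk,k\ra=\int|DA|^2+\tfrac13|\sigma|^2+\tfrac s{12}|A|^2.
\]
Now $Q(k_A)=(Pk_A,k_A)-\frac13(\delta k_A,\delta k_A)-\frac\Lambda3(k_A,k_A)$. Apply the last formula to $A/x$, and use \eqref{conf} and \eqref{ein}:
\begin{align*}
\tfrac12Q(k_A)={}&\int x^{-2}\Big(\Big|DA-\frac\gamma x\Big|^2+\frac13\Big|\sigma-\frac\beta x\Big|^2-\frac13\Big|\sigma-\frac{4\beta}x\Big|^2+\Big(\frac{2p}{x^2}-\frac tx\Big)|A|^2\Big)\\
={}&\int x^{-2}|DA|^2-2\re\int x^{-3}\big(\la DA,\gamma\ra-\la\beta,\sigma\ra\big)\\
&-\int x^{-3}\Big(\Big(t-\frac{3p}x\Big)|A|^2+\frac6x|\beta|^2\Big).
\end{align*}
Then \eqref{rel} with $n=-3$ gives \eqref{id1}.

For \eqref{id2}, put $\tilde\nabla_j=\nabla_j+3x_j/x$, which is the adjoint of $-\nabla_{\bar j}$ in $L^2(x^3)$. Put also
\[
\Sigma_{j\bar k}=R_{j\bar k}+3(\log x)_{j\bar k}=\mu\delta_{jk}+x_{j\bar k}/x-3x_jx_{\bar k}/x^2 .
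\]
Then $[\nabla_{\bar l},\tilde\nabla_j]B_k=R_{j\bar lk\bar q}B_q+\Sigma_{j\bar l}B_k$. Write $\Sigma(B)=\Sigma_{j\bar k}\la B_k,B_j\ra$, and similarly $\Ric(B)$. Integration by parts gives
\begin{align*}
\int x^3\la\tilde\nabla_jB_k,\tilde\nabla_jB_k\ra&=\int x^3\big(|D^*B|^2-\Ric(B)-\Sigma_{j\bar j}|B|^2\big),\\
\int x^3\la\tilde\nabla_jB_k,\tilde\nabla_kB_j\ra&=\int x^3\big(|\sigma|^2-\Ric(B)-\Sigma(B)\big).
\end{align*}
The left sides differ by $\int x^3|DB+3\gamma/x|^2$, and $|D_s^*B|^2=|D^*B|^2-\frac12|\sigma|^2$. Thus
\[
\int x^3|D_s^*B|^2=\int x^3\Big(\Big|DB+\frac{3\gamma}x\Big|^2+\frac12|\sigma|^2+\Big(\mu+\frac tx\Big)|B|^2-\frac Hx-\frac{3|\gamma|^2}{x^2}\Big).
\]
After subtracting the two squares in \eqref{id2}, we are left with
\[
\int x^2\Big(2\re\big(\la DB,\gamma\ra-\la\beta,\sigma\ra\big)+(x\mu+t)|B|^2-H+\frac2x\big(|\gamma|^2-|\beta|^2\big)\Big).
\]
By \eqref{rel} with $n=2$, this equals $\int x^2\big(\la\m B,B\ra+(x\mu-t)|B|^2\big)$. Finally $x\mu-t=xs/4$.
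\end{proof}

\section{Infinitesimal rigidity and the index}\label{sec:rig}

In this section $M$ is compact or ALF, and $\cH^\pm$ denotes the space of closed $L^2$ sections of $\Lambda^2_\pm$.

\subsection{ALF ends}\label{sec:ends}
We write $U=\Oi(r^\alpha)$ if $|\nabla^lU|_g=O(r^{\alpha-l})$ for all $l\geq0$. We call $U$ rapidly decreasing if this holds for every $\alpha$. The number $\eps>0$ is arbitrarily small and may increase slightly from one line to the next.

The ALF instantons listed in the introduction are explicit, and have the following properties \cite{BG}. The end, or its $\mathbb Z$-cover in the AF case, is a principal $S^1$- or $\mathbb R$-bundle over the exterior of a ball in $\mathbb R^3$. Let $y$ be the coordinate on $\mathbb R^3$ and $r=|y|$, extended to a positive invariant function on $M$. After scaling $x$ by a constant, $K$ generates the principal action, and
\[
g=dy^2+\eta^2+\Oi(r^{-1}),\qquad 1/x=r+\Oi(1),\qquad J=\Oi(1).
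\]
Here $\eta$ is a connection form, and $d\eta$ is a constant multiple of the area form of $S^2$. In the AF case $\eta=d\tau$, and the deck group is generated by $(y,\tau)\mapsto(R_\vartheta y,\tau+\ell)$. The \emph{twist} $R_\vartheta$ is a rotation about the $y^3$-axis, and is the identity only for Schwarzschild. The Kerr and Chen-Teo families, together with these expansions, are locally smoothly parametrized by $(\ell,\vartheta)$. For Taub-NUT and Taub-bolt we take the twist to be the identity.

It follows that $g$ has bounded geometry, that $\hat g$ is complete and of finite volume, and that $2p/x^2=|K|_g^2\to1$. In the coframe $(dy^a,\eta)$, whose covariant derivative is $\Oi(r^{-2})$, the components of an invariant tensor are functions of $y$. A tensor on the end is called constant, polynomial or homogeneous if these components are.

Let $H^l_\alpha$, $l=0,1$, be the space of invariant tensors with
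\[
\sum_{j\le l}\int r^{2j-2\alpha-3}|\nabla^jU|_g^2\,dv_g<\infty,
\]
and let $H^{-1}_{\alpha-2}$ be the dual of $H^1_{-1-\alpha}$. Without a subscript, $H^{\pm1}$ are the ordinary Sobolev spaces of $g$.

\begin{lemma}\label{lem:fred}
Let $\cP$ be $\Delta$ on forms or $2L$ on symmetric tensors.
\begin{enumerate}
\item[(i)] For $\alpha\notin\mathbb Z$, $\cP:H^1_\alpha\to H^{-1}_{\alpha-2}$ is Fredholm, and its range is the annihilator of its kernel in $H^1_{-1-\alpha}$. If $U\in H^0_\alpha$ and $\cP U=\Oi(r^{\alpha-2})$, then $U=\Oi(r^\alpha)$. If moreover $\cP U=\Oi(r^{\alpha-3})$, then $U=U_n+\Oi(r^{\alpha-1})$, where the components of $U_n$ are harmonic and homogeneous of degree $n=\lfloor\alpha\rfloor$.
\item[(ii)] In weight $m\ne0$, $\cP:r^\alpha H^1\to r^\alpha H^{-1}$ is Fredholm of index zero for all $\alpha$. If $U\in r^\alpha L^2$ and $\cP U$ is rapidly decreasing, then so is $U$.
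\end{enumerate}
On functions and $1$-forms, $\Delta$ is onto in (i) when $\alpha>-1$, and bijective in (ii).
\end{lemma}

\begin{proof}
On invariant tensors, $\cP$ acts on components as
\[
-\partial_a\partial_a+\Oi(r^{-1})\partial^2+\Oi(r^{-2})\partial+\Oi(r^{-3}).
\]
So (i) is the usual theory on an end of $\mathbb R^3$ \cite[\S1]{Bar}. One patches the Euclidean parametrix, which commutes with the twist, to an interior parametrix averaged over the torus.

In weight $m\neq0$, the relations $\cL_KU=imU$ and $\nabla K=\Oi(r^{-2})$ give $|\nabla U|\ge\frac12|m||U|$ near infinity. Hence $r^{-\alpha}\cP r^\alpha:H^1\to H^{-1}$ is coercive modulo a compact operator, and has index zero. As $\alpha$ increases, the kernel of $\cP$ can only grow and the cokernel can only shrink, so both are independent of $\alpha$. With interior estimates this proves (ii).

The last assertion holds because harmonic functions and $1$-forms that tend to zero vanish, by the maximum principle.
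\end{proof}

For each $e\in\mathbb R^3$ fixed by the twist, the lemma gives an invariant harmonic function $y_e=e\cdot y+\Oi(r^\eps)$. These are the asymptotically linear functions of Theorem \ref{thm:index}. By \eqref{std}, the Hessian $\nabla dy_e=\Oi(r^{-2+\eps})$ is TT and lies in $\ker L$.

\begin{lemma}\label{lem:forms}
If $M$ is ALF, then $\dim\cH^-=b_2(M)$. The elements of $\cH^-$ are invariant and $\Oi(r^{-2})$, and $\cH^-$ is the kernel of $\Delta$ on anti-self-dual forms in $H^1_{-\eps}$.
\end{lemma}

\begin{proof}
Let $\cH=\cH^+\oplus\cH^-$. A component $\psi$ of weight $m\ne0$ of an element of $\cH$ is rapidly decreasing and coclosed, and $im\psi=d\iota_K\psi$. Hence it vanishes. So $\cH\subset H^0_{-3/2}$, and Lemma \ref{lem:fred} gives the decay.

Conversely, an anti-self-dual $\psi\in H^1_{-\eps}$ with $\Delta\psi=0$ equals $c/r+\Oi(r^{-1-\eps})$ with $c$ constant. Integration by parts shows $d\psi=0$. Then $dr\wedge c=0$, so $c=0$ and $\psi=\Oi(r^{-2})$.

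The space $\cH^+$ is conformally invariant. For the complete K\"ahler metric $\hat g$, the Hodge Laplacian on $\Lambda^2_+$ is $\hat\nabla^*\hat\nabla$ on multiples of $\omega$, and $\hat\nabla^*\hat\nabla+s/2$ on $\omega^\perp$. Hence $\cH^+=\mathbb R\omega$. It remains to show that $\cH\to H^2(M)$ is onto, with kernel spanned by the nonzero harmonic form $dK^\flat$.

Every class has a representative which on the end is a multiple of the area form of $S^2$. This representative is in $L^2$, and its harmonic projection lies in the same class. Next let $\psi=d\theta\in\cH$, with $\theta$ invariant. Since $d(\theta(K))=-\iota_K\psi$, we may subtract a multiple of $K^\flat$ to get $\theta(K)=\Oi(r^{-1})$. On the end, $\theta-\theta(K)\eta$ is then a form in $y$ whose differential is $O(r^{-2})$. Remove its radial component by subtracting an exact form, and integrate along rays. This gives $|\theta|=O(r^{-1}\log r)$, so $(\psi,\psi)=0$ by Stokes' theorem.
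\end{proof}

\subsection{A vanishing theorem}

\begin{lemma}\label{lem:van}
Let $A\in L^2(x^{-3})$ have weight $m\ge0$, and be orthogonal in that space to $S\varphi$ for all $\varphi\in C_c^\infty(M,\mathbb C)$.
\begin{enumerate}
\item[(i)] If $DA=0$, then $A=0$.
\item[(ii)] If $m>0$, $A\neq0$ and $DA\in L^2(x^{-2})$, then $m\|A\|_{-3}^2<\|DA\|_{-2}^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), $A$ solves
\begin{equation}\label{harm}
DA=0,\qquad \nabla_{\bar j}\nabla_{\bar k}(x^{-3}A_{jk})=0 .
\end{equation}
At a real covector with $(1,0)$-part $\zeta\ne0$, the kernel of the symbol of $D$ is spanned by $\zeta\otimes\zeta$, on which the second symbol is nonzero. So the system is overdetermined elliptic, and $A$ is smooth.

Suppose first that $M$ is compact. The blow-up of $\mathbb{CP}^2$ at one or two points has $H^1(T^{1,0})=H^1(\mathcal O)=0$. Regard $\bar A$ as a $\bar\partial$-closed $(0,1)$-form with values in $T^{1,0}$. Then $A_{jk}=\nabla_j\theta_k$ for some $\theta$. Symmetry of $A$ gives $\partial\theta=0$, so $\theta=\partial\varphi$ and $A=S\varphi$. Hence $A=0$.

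Now let $M$ be ALF. Interior estimates for \eqref{harm} on unit balls of $g$ give $\hat\nabla A\in L^2(x^{-1})$. Define
\[
\zeta=\sigma-2\beta/x,\qquad \nu^1=x^{-3}(\sigma-3\beta/x),\qquad \nu^2=x^{-2}(\sigma-4\beta/x).
\]
Then $\zeta\in L^2(x^{-1})$ and $\nu^a\in L^2(x^{n_a})$, where $n_1=5$ and $n_2=3$. These bounds allow us to apply \eqref{rel} to $A$ with $n=-2$, by cutting off. Using \eqref{ein}, we get
\begin{equation}\label{zero}
\int x^{-2}\Big(m+\frac{sx}{12}\Big)|A|^2+2\re\int x^{-2}\la\zeta,\beta\ra=0 .
\end{equation}
It suffices to show that the second term is nonnegative. We do this using potentials for $\nu^1$ and $\nu^2$.

\emph{Step 1.} We have $\nu^1_k=\nabla_{\bar j}(x^{-3}A_{jk})$ and $\nu^2=x\nu^1-x^{-3}\beta$. So \eqref{harm} and $x_{\bar j\bar k}=0$ give $\nabla_{\bar k}\nu^a_k=0$. We claim that $\nu^a$ is a limit in $L^2(x^{n_a})$ of forms $D^*\chi^a$, where $\chi^a$ is a compactly supported $(2,0)$-form of weight $m$. Write $n=n_a$. By duality, we must show that $\int\la\nu^a,\theta\ra=0$ for every $\partial$-closed $(1,0)$-form $\theta\in L^2(x^{-n})$ of weight $m$.

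By \eqref{ein},
\[
R_{j\bar k}+2(\log x)_{j\bar k}\ge\Big(\mu-\frac{2p}{x^2}\Big)\delta_{jk}=\frac s6\,\delta_{jk};
\]
this positivity was observed by LeBrun \cite{LeB97}. We use H\"ormander's theorem \cite[VIII.6]{Dem} in conjugate form. It says that on a complete K\"ahler manifold with $R_{j\bar k}+\Phi_{j\bar k}\ge\kappa\delta_{jk}$ for a positive function $\kappa$, a $\partial$-closed $\theta$ with $\int\kappa^{-1}|\theta|^2e^{-\Phi}<\infty$ equals $\partial v$ with $\int|v|^2e^{-\Phi}<\infty$. As $n\ge3$, we obtain $\theta=\partial v$ with $v\in L^2(x^{-2})$ of weight $m$.

To improve the decay of $v$, let $w=x^{-3}(x+\lambda)^{2-n}$ with $\lambda>0$. By \eqref{div}, \eqref{ein} and a cutoff,
\[
2\re\int w\,(Vv)\bar v=\int(mw-tw-pw')|v|^2\ge\int xw\Big(\frac s{12}+\frac p{x^2}\Big)|v|^2 .
\]
The last bracket has a positive lower bound, and $|Vv|\le Cx|\theta|$. So $\int xw|v|^2\le C\int xw|\theta|^2$ uniformly in $\lambda$, and therefore $v\in L^2(x^{-n})$. Another cutoff gives $\int\la\nu^a,\partial v\ra=0$, which proves the claim.

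\emph{Step 2.} Since $DA=0$, the tensor $\nabla_lA_{jk}$ is totally symmetric. The Ricci identity and \eqref{ein} give
\[
D\beta=x_{1\bar q}A_{q2}-x_{2\bar q}A_{q1},\qquad D\sigma=-R_{1\bar q}A_{q2}+R_{2\bar q}A_{q1}=2x^{-1}D\beta .
\]
Hence $D(x\zeta)=\partial x\wedge\sigma$ and $D(x^2\zeta)=\partial x\wedge(2x\sigma-2\beta)$. Substituting $\sigma=4x^3\nu^1-3x^2\nu^2$ and $\beta=x^4\nu^1-x^3\nu^2$, we find
\[
D(x^2\zeta)=G_{1b}\,\partial x\wedge\nu^b,\quad -D(x\zeta)=G_{2b}\,\partial x\wedge\nu^b,\quad
G=\begin{pmatrix}6x^4&-4x^3\\-4x^3&3x^2\end{pmatrix}.
\]
Both $G$ and $G'=dG/dx$ are positive semidefinite. Along the sequences of Step 1,
\begin{equation}\label{lim}
\int x^{-2}\la\zeta,\beta\ra=\int\la x^2\zeta,\nu^1\ra-\la x\zeta,\nu^2\ra=\lim\int G_{ab}\la\partial x\wedge\nu^b,\chi^a\ra .
\end{equation}
For a $(2,0)$-form $\chi$ of weight $m$,
\[
2\,\partial x\wedge D^*\chi=-2\hat\nabla_{\bar V}\chi=(m-t)\chi-\hat\nabla_{\hat\nabla x}\chi.
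\]
So by \eqref{div}, for any real symmetric matrix $F(x)$,
\begin{equation}\label{F}
2\re\int F_{ab}\la\partial x\wedge D^*\chi^b,\chi^a\ra=\int(mF_{ab}+pF'_{ab})\la\chi^b,\chi^a\ra .
\end{equation}
Taking $F=\operatorname{diag}(x^4,x^2)$ and using Cauchy-Schwarz shows that $\sqrt p\,\chi^a/x$ stays bounded in $L^2(x^{n_a})$. As $|G_{ab}|\le6x^{(n_a+n_b)/2-1}$, we may therefore replace $\nu^b$ by $D^*\chi^b$ in the limit \eqref{lim}. Now \eqref{F} with $F=G$ shows that the real part of \eqref{lim} is nonnegative. By \eqref{zero}, $A=0$. This proves (i).

For (ii) we use H\"ormander's duality argument. By (i), the kernel of $D$ in the weight $m$ part of $L^2(x^{-3})$ is the closure of the image of $S$. So $A$ is orthogonal to this kernel, and hence $A=\lim x^3D_s^*B_l$ with $B_l$ compactly supported of weight $m$. By \eqref{id2},
\[
\limsup\int x^2(m+sx/4)|B_l|^2\le\|A\|_{-3}^2 .
\]
Since $\|A\|_{-3}^2=\lim\int\la DA,B_l\ra$, Cauchy-Schwarz gives
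\[
\|A\|_{-3}^2\le\int\frac{|DA|^2}{x^2(m+sx/4)} .
\]
As $s>0$, (ii) follows.
\end{proof}

\subsection{Positivity of the second variation}
For an anti-self-dual form $\psi$, write $\psi_J=\psi(\cdot,J\cdot)$. These are the trace-free $J$-invariant symmetric tensors.

\begin{lemma}\label{lem:pos}
Let $h$ be the real part of a TT tensor of weight $m\ge0$, and suppose that
\begin{equation}\label{orth}
(h,x^2\psi_J)=0\quad\text{for all }\psi\in\cH^- .
\end{equation}
If $M$ is ALF, assume that $h$ is rapidly decreasing when $m>0$, and $\Oi(r^{-2+\eps})$ when $m=0$. Then $(Lh,h)\ge0$. If equality holds, then either $h=0$, or $M$ is ALF and $h=\nabla dy_e$ for some $e$.
\end{lemma}

\begin{proof}
We first fix the gauge by an infinitesimal version of Moser's argument. Write the $J$-invariant part of $x^2h$ as $a_J$. By \eqref{orth}, $a\perp\cH^-$. So there is an anti-self-dual $f$, with weights $\pm m$, such that $\Delta f=2(dd^*f)^-=a$. This follows from Hodge theory if $M$ is compact, and from Lemmas \ref{lem:fred} and \ref{lem:forms}, with $\alpha=-1+\eps$, if $M$ is ALF.

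Define $X$ by $\iota_X\omega=-4d^*f$, and let $\xi$ be its $g$-dual. Then $2x^2\delta_0^*\xi$ is the trace-free part of $\cL_X\hat g$, whose $J$-invariant part is $(d\iota_X\omega)^-_J=-2a_J$. Hence
\[
h+\delta_0^*\xi=k_A
\]
for some $A$ with weights $\pm m$.

We check the decay in the ALF case. If $m>0$, everything is rapidly decreasing. If $m=0$, then $a=\Oi(r^{-4+\eps})$, so $f=xc+\Oi(r^{-2+\eps})$, where $c$ is anti-self-dual and constant up to $\Oi(r^{-1})$. The $g$-gradient of $x$ is $-x^2JK$, and $c$ commutes with $J$. Therefore
\[
X=4x^{-2}J(d^*f)^\sharp=-4(\iota_Kc)^\sharp+\Oi(r^{-1+\eps}).
\]
Thus $\xi$ is bounded, and $\nabla\xi$ and $k_A$ are $\Oi(r^{-2+\eps})$. No boundary terms arise in \eqref{gauge} or \eqref{id1}.

The bracket in \eqref{gauge} is nonnegative and vanishes only if $u=0$. In the compact case this is the Lichnerowicz-Obata bound $\lambda_1>\frac43\Lambda$, since $u$ has mean zero. Using \eqref{ham}, we conclude that for every real $\phi\in C_c^\infty$
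\begin{equation}\label{low}
(Lh,h)\ge Q(k_{A-iS\phi}).
\end{equation}
Assume now that $(Lh,h)\le0$. We shall find real $\phi_l\in C_c^\infty$ with
\begin{equation}\label{approx}
\|A-iS\phi_l\|_{-3}\to0 .
\end{equation}

\emph{The case $m>0$.} Write $A=A_++A_-$, with weights $\pm m$. Choose $\varphi_l\in C_c^\infty$ of weight $m$ such that $A_+-iS\varphi_l$ converges in $L^2(x^{-3})$ to the component $A^\perp$ of $A_+$ orthogonal to the image of $S$. Then $DA^\perp=DA_+$. Put $\phi_l=\varphi_l+\bar\varphi_l$. By \eqref{low} and \eqref{id1},
\[
0\ge\|DA^\perp\|_{-2}^2-m\|A^\perp\|_{-3}^2+\|DA_-\|_{-2}^2+m\limsup\|A_--iS\bar\varphi_l\|_{-3}^2 .
\]
Lemma \ref{lem:van}(ii) forces $A^\perp=0$ and $A_--iS\bar\varphi_l\to0$. This is \eqref{approx}.

\emph{The case $m=0$.} Here \eqref{gauge} and \eqref{id1} give $DA=0$ and $d^*\xi=0$. Let $\mathcal R$ be the closure in $L^2(x^{-3})$ of the tensors $S\phi$ with $\phi$ real, invariant and compactly supported. The $(2,0)$-part of the $g$-Hessian of $\phi/x$ is $x^{-1}S\phi$. So for any $A'$,
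\[
(d^*\delta k_{A'},\phi/x)=2\re\int x^{-3}\la A',S\phi\ra .
\]
By \eqref{dd}, the left side vanishes for $A'=A$. It also vanishes for $A'=-iS\phi'$ with $\phi'$ real and invariant: the Hamiltonian flow of $\phi'$ preserves $\omega$ and $x$, so $d^*\xi_{\phi'}=0$. Thus $A$ and $i\mathcal R$ are orthogonal to $\mathcal R$ for the real inner product. By Lemma \ref{lem:van}(i), $A\in\mathcal R\oplus i\mathcal R$. Hence $A\in i\mathcal R$, which is \eqref{approx} with invariant $\phi_l$.

Put $\xi_l=-\xi-\xi_{\phi_l}$. Then \eqref{approx} says that $\delta_0^*\xi_l\to h$ in $L^2(x\,dv_g)$. If $M$ is compact or $m>0$, we get $(h,h)=\lim(h,\delta_0^*\xi_l)=0$.

In the remaining case the $\xi_l$ are coclosed elements of $H^1_{1/2}$, and $\delta^*\xi_l\to h$ in $H^0_{-1/2}$. On coclosed forms $2\delta\delta^*=\Delta$, and $\Delta$ is Fredholm on $H^1_{1/2}$. So $\delta^*$ has closed range on the coclosed subspace. Hence $h=\delta^*\xi'$ with $\xi'\in H^1_{1/2}$ and $\Delta\xi'=2\delta h=0$. By Lemma \ref{lem:fred}, $\xi'$ is asymptotic to a constant form $c\eta+e\cdot dy$, with $e$ fixed by the twist. The harmonic form $\xi'-cK^\flat-dy_e$ tends to zero and therefore vanishes. So $h=\nabla dy_e$ and $Lh=0$.
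\end{proof}

\subsection{Proof of Theorem \ref{thm:index}}
Let $b=\dim\cH^-$. This is $b_2^-(M)$ in the compact case and $b_2(M)$ in the ALF case.

The lower bound is the argument of Biquard and Ozuch \cite{BO}. For $0\ne\psi\in\cH^-$ let $k=x^{-1}\psi_J$. Since $\psi$ is closed and $\omega$ is $\hat g$-parallel, $\hat\delta\psi_J=0$ and $\hat P\psi_J=-\frac s6\psi_J$. By \eqref{conf}, $Pk$ is a negative constant multiple of $x^2\psi_J$, and this tensor is TT.

Write $k=k_0+\delta_0^*\xi$ with $k_0$ TT. In the ALF case, where $k=\Oi(r^{-1})$, we solve $\Delta\xi'=2\delta k$ and $\Delta v=d^*\xi'$, and take $\xi=\xi'-\frac13dv=\Oi(r^\eps)$. Both $Pk_0=(L+\Lambda/3)k_0$ and $Pk$ are TT, so
\[
(Pk_0,k_0)=(Pk_0,k)=(k_0,Pk)=(k,Pk)<0 .
\]
Thus $L+\Lambda/3$ is negative definite on a $b$-dimensional space of TT tensors. In the ALF case these tensors are $\Oi(r^{-1+\eps})$, so negativity survives a cutoff. Also, the negative spectrum is discrete because the curvature tends to zero. In both cases $L$ has at least $b$ eigenvalues below $-\Lambda/3$.

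For the upper bound in the compact case, let $E$ be the sum of the TT eigenspaces with eigenvalue $\le0$. In the ALF case let $E$ be any finite sum of eigenspaces with negative eigenvalue. Its elements decay exponentially, and they are TT by \eqref{std}, since $\Delta\geq0$. If $\dim E>b$, the subspace of $E$ defined by \eqref{orth} is nonzero and preserved by the torus. It then contains a nonzero real part of a tensor of a single weight, which contradicts Lemma \ref{lem:pos}. This proves (b) and the count in (a).

Finally let $M$ be ALF, $Lh=0$ and $h\to0$. Then $\tr h$ and $\delta h$ are harmonic and tend to zero, so $h$ is TT. Its components of nonzero weight are rapidly decreasing, and they satisfy \eqref{orth} because $\cH^-$ is invariant. They vanish by Lemma \ref{lem:pos}. So $h$ is invariant, and two applications of Lemma \ref{lem:fred} give $h=c/r+\Oi(r^{-2+\eps})$ with $c$ constant. The condition $\delta h=0$ makes $c$ a multiple of $\eta^2$, and then $\tr h=0$ gives $c=0$. For $k$ as above, $(h,Pk)=(Ph,k)=0$, which is \eqref{orth}. By Lemma \ref{lem:pos}, $h=\nabla dy_e$. \qed

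\subsection{Proof of Theorem \ref{thm:rigid}}
Each weight component of $h$ solves the linearized equation and obeys the same growth bound. For a component $h'$ of nonzero weight, solve $\Delta\xi=-2\mathcal Bh'$ by Lemma \ref{lem:fred}(ii). Then $h'+\delta^*\xi$ is annihilated by $\mathcal B$, hence by $L$. So it is rapidly decreasing, and it vanishes by Theorem \ref{thm:index}. By Fej\'er summation, the difference between $h$ and its invariant part is a $C^\infty_{\rm loc}$ limit of tensors $\cL_{X_l}g$.

Such a limit is itself a Lie derivative. Indeed, $\nabla^2X$ is a linear expression in $X$ and $\nabla\cL_Xg$. So $X$ is controlled on compact sets by $\cL_Xg$ and the $1$-jet of $X$ at one point. Choose the jets of the $X_l$ orthogonal to those of the Killing fields. If they were unbounded, a rescaled subsequence would converge to a nonzero Killing field with such a jet, which is impossible. Hence a subsequence of $X_l$ converges. We may therefore assume that $h$ is invariant.

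Suppose $|h|=O(r^{n+\eps})$ for an integer $n\ge-1$. Solving $\Delta\xi=-2\mathcal Bh$ with $\xi\in H^1_{n+1+\eps}$ gives
\begin{equation}\label{exp}
L(h+\delta^*\xi)=0,\qquad h+\delta^*\xi=h_n+\Oi(r^{n-1+\eps}),
\end{equation}
where $h_n$ is homogeneous of degree $n$, and polynomial if $n\ge0$. Call a polynomial tensor $h_n$ \emph{trivial} if $h_n(K,K)=0$, the form $h_n(K,\partial_a)dy^a$ is closed, and the $dy\,dy$ part has zero linearized Euclidean curvature. The last condition is automatic for $n\le1$.

By the Poincar\'e lemma and Saint-Venant's theorem, a trivial $h_n$ is the flat symmetrized derivative of a polynomial $1$-form of degree $n+1$. By averaging, this form can be taken invariant under the twist. So a trivial $h_n$ can be removed by a Lie derivative, with error $\Oi(r^{n-1})$. If $|h|=o(r^n)$, then $h_n$ is trivial. Indeed, dilating $y$ in \eqref{exp} exhibits $h_n$ as a distributional limit on $\mathbb R^3\setminus\{0\}$ of flat symmetrized derivatives of invariant $1$-forms, and these satisfy the three conditions.

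\emph{Part (a).} Taking $n=1$ reduces us to $h=\Oi(r^\eps)$. For $n=0$, the tensor $h_0-c(dy^2+\eta^2)$ is trivial when $c=h_0(K,K)$. So subtracting $cg$ and a Lie derivative reduces us to $h=\Oi(r^{-1+\eps})$. For $n=-1$, \eqref{exp} is a decaying element of $\ker L$, which is a Hessian by Theorem \ref{thm:index}.

\emph{Part (b).} Taking $n=2$ and then $n=1$, we may assume $h=h_1+\Oi(r^\eps)$. Identify the ends of nearby members of the family by $(y,\tau)\mapsto(R_{(\vartheta-\vartheta_0)\tau/\ell}\,y,\tau)$. Then
\[
\partial_\vartheta g=2\ell^{-1}(y^1dy^2-y^2dy^1)\,d\tau+\Oi(1).
\]
The differential of $h_1(K,\partial_a)dy^a$ is constant and fixed by the twist. So it is a multiple of $dy^1\wedge dy^2$; for Schwarzschild we choose the axis of the Kerr family to arrange this. Subtracting a multiple of $\partial_\vartheta g$ and a Lie derivative, we reach
\[
h=(e\cdot y)(\eta^2-dy^2)+\Oi(r^\eps),
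\]
with $e$ fixed by the twist. Now $\mathcal Bh=\Oi(r^{-1+\eps})$, so a further gauge change with $\xi=\Oi(r^{1+\eps})$ achieves $Lh=0$ and keeps this expansion.

Since $\Delta|K|^2=-2|\nabla K|^2\not\equiv0$, Lemma \ref{lem:fred} and the divergence theorem give $|K|^2=1-2M_0/r+\Oi(r^{-2+\eps})$ with $M_0>0$. The trace-free tensor $k=\nabla dy_e\in\ker L$ therefore satisfies
\[
k(K,K)=\tfrac12\la dy_e,d|K|^2\ra_g=M_0\,(e\cdot y)\,r^{-3}+\Oi(r^{-3+\eps}).
\]
Green's formula gives
\[
0=\lim_{R\to\infty}\oint_{r=R}\big(\la\nabla_rh,k\ra_g-\la h,\nabla_rk\ra_g\big)dA_g=6M_0\lim_{R\to\infty}\oint_{r=R}\frac{(e\cdot y)^2}{r^4}\,dA_g .
\]
So $e=0$, and part (a) finishes the proof.

\emph{Sharpness.} On Taub-NUT, adding a small multiple of $y^3$ to the Gibbons-Hawking potential gives a smooth invariant solution $h$ with $|h|=O(r)$, for which $h(K,K)$ grows linearly. On Schwarzschild, the static quadrupole distortion of \cite{GH}, normalized to preserve the surface gravity, gives one with $|h|=O(r^2)$, for which $h(K,K)$ grows quadratically.

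On the other hand, suppose $X$ is invariant, as we may by averaging, and $|\cL_Xg|=O(r^n)$. Integration along radial geodesics gives $X(r)=O(r^{n+1})$. Since $|K|$ is radial on both spaces, $(\cL_Xg)(K,K)=X|K|^2=O(r^{n-1})$. As $g(K,K)$ and $\partial_\vartheta g(K,K)$ are bounded, the conclusions of (a) and (b) fail for these two solutions. \qed

\section{The ALE case}\label{sec:ALE}

\subsection{Fixed points}
Let $(M,g)$ be ALE. Li \cite{Li1} proved the following. Adding one point $q$, with group $\Gamma\subset U(2)$, makes $(M,\hat g)$ a compact K\"ahler orbifold. The function $x$ extends smoothly, with a nondegenerate minimum $x(q)=0$, and the flow of $K$ is periodic. If $\Gamma\subset SU(2)$, then $g$ is Eguchi-Hanson with reversed orientation. It therefore suffices to show that $|\Gamma|=2$. We do this using the fixed points of $K$. Fixed point data were used to study instantons in \cite{AADNS,AL}, and the facts we need on Hamiltonian circle actions can be found in \cite{Kar}.

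Scale $x$ so that $K$ generates an effective action of period $2\pi$. At a fixed point in $M$, the weights $w_1,w_2$ of the action are the eigenvalues of $x_{j\bar k}$, and they are coprime integers. There $p=0$, so \eqref{ein} gives
\begin{equation}\label{N}
N:=-(w_1+w_2)=-t=sx/12=Cx^2,
\end{equation}
where $C>0$ is the same for all fixed points. Thus $N$ is a positive integer which increases strictly with $x$.

The function $1/x$ is a proper Morse-Bott function on $M$ with even indices. So $x$ has exactly one locally maximal critical component. By \eqref{N}, the other fixed points in $M$ are saddles $P_i$ with weights $(a_i,-a_i-N_i)$, where $a_i,N_i\ge1$.

\subsection{Proof of Theorem \ref{thm:ALE}}
Suppose first that the maximum is an isolated point, with weights $(-a,-b)$. Then $N_i<a+b$ for all $i$.

If $a_i\ge2$, a sphere fixed by $\mathbb Z_{a_i}$ joins $P_i$ to a higher fixed point $P'$, where its tangential weight is $-a_i$. The normal weights at its two poles agree modulo $a_i$. Hence $N(P')\equiv N_i$ modulo $a_i$, and since $N(P')>N_i$ we get $N(P')>a_i$. A saddle with negative weight $-a_i$ has $N<a_i$, so $P'$ is the maximum. Therefore each $a_i\ge2$ equals $a$ or $b$, each such value occurs at most once, and $N_i\equiv a+b$ modulo $a_i$.

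We apply the localization formula to the equivariant symplectic form (see \cite{DH}, and \cite{Mei} for orbifolds). It says that the sum of $x/(w_1w_2)$ over the fixed points, each term divided by the order of the local group, is zero. The point $q$ contributes nothing, so by \eqref{N}
\[
\frac{\sqrt{a+b}}{ab}=\sum_i\frac{\sqrt{N_i}}{a_i(a_i+N_i)} .
\]
Write $a+b=dk^2$ with $d$ squarefree, and note that $a$ is coprime to $dk$. Square roots of distinct squarefree integers are linearly independent over $\mathbb Q$, and all terms on the right are positive. Hence $N_i=dk_i^2$ with $1\le k_i<k$, and
\begin{equation}\label{dio}
\frac k{ab}=\sum_i\frac{k_i}{a_i(a_i+dk_i^2)} .
\end{equation}
There are three cases, and each is impossible.

\emph{Some $a_i$ equals $1$.} Since $ab\ge a+b-1$, \eqref{dio} gives
\[
dk-1/k\le ab/k\le dk_i+1/k_i.
\]
This forces $k_i=1$, $k=2$ and $d=1$, so $\{a,b\}=\{1,3\}$. The left side of \eqref{dio} is $\frac23$. The terms on the right equal $\frac12$, except for at most one which equals $\frac1{12}$. They cannot add up to $\frac23$.

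\emph{There is one saddle, say with $a_1=a\ge2$.} Then \eqref{dio} reads $k(a+dk_1^2)=k_1(dk^2-a)$. So $k$ divides $ak_1$, and hence $k_1$. This contradicts $k_1<k$.

\emph{There are two saddles, with $2\le a_1=a<b=a_2$.} Since $dk_2^2\equiv a$ modulo $b$ and $0<dk_2^2<a+b$, we have $dk_2^2=a$. So $d=1$, $b=k^2-k_2^2$ and $\gcd(k,k_2)=1$. Now \eqref{dio} gives
\[
\frac{k_1}{a+k_1^2}=\frac{k^3-k_2^3}{bk^2}=\frac{k^2+kk_2+k_2^2}{k^2(k+k_2)} .
\]
The last numerator is congruent to $k_2^2$ modulo both $k$ and $k+k_2$, so that fraction is in lowest terms. Thus $k_1>k^2$, again a contradiction.

It follows that the maximum is attained on a complex curve $Y$, with weights $(0,-1)$. There $N=1$, so there are no saddles. The regular level sets of $x$ are then circle bundles over $Y$ of degree $n=Y\cdot Y$, up to sign, and they are diffeomorphic to $S^3/\Gamma$. Hence $Y$ is a sphere and $|\Gamma|=|n|$. By \cite{DH}, the area of the symplectic quotient is affine in $x$ with slope $2\pi n$. It vanishes at $x=0$, so $Y$ has area $2\pi n\,x(Y)$.

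On $Y$ we have $t=-1$ and $s=12/x$. By \eqref{ein}, the Ricci form of $\hat g$ restricts to $\mu\,\omega=2\omega/x$ on $Y$. Integrating it and using the adjunction formula, we get
\[
n+2=c_1\cdot Y=2n.
\]
So $n=2$ and $\Gamma=\{\pm1\}\subset SU(2)$. \qed

\end{document}
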